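\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{nota}[lemma]{Notation}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{rk}[lemma]{Remark}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\bcube}{{\ol{\square}}}
\newcommand{\Ztr}{\Z_{\mathrm{tr}}}
\newcommand{\Nis}{{\mathrm{Nis}}}
\newcommand{\Zar}{{\mathrm{Zar}}}
\newcommand{\ua}{\underline{a}}
\newcommand{\Sig}{\underline{\Sigma}^{\mathrm{fin}}}
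\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\NST}{\mathbf{NST}}
\newcommand{\DM}{\mathbf{DM}^{\mathrm{eff}}}
\newcommand{\MCor}{\mathbf{MCor}}
\newcommand{\MNST}{\mathbf{MNST}}
\newcommand{\MDM}{\mathbf{MDM}^{\mathrm{eff}}}
\newcommand{\ulMCor}{\mathbf{\underline{M}Cor}}
\newcommand{\ulMPST}{\mathbf{\underline{M}PST}}
\newcommand{\ulMNST}{\mathbf{\underline{M}NST}}
\newcommand{\ulMDM}{\mathbf{\underline{M}DM}^{\mathrm{eff}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\colim}{\varinjlim}
\newcommand{\iso}{\xrightarrow{\sim}}

\title{The homotopy $t$-structure on motives with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a connectivity theorem for the motives with modulus of Kahn, Miyazaki, Saito and Yamazaki over any field. In characteristic zero, or under resolution of singularities, it implies that their two triangulated categories, built from proper and from arbitrary modulus pairs, carry a homotopy $t$-structure. The heart consists of the strictly cube invariant sheaves.
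\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Kahn, Miyazaki, Saito and Yamazaki set up sheaf theory on modulus pairs in \cite{I,II}. In \cite{III} they used it to construct triangulated categories of \emph{motives with modulus}, which enlarge Voevodsky's category $\DM$ beyond $\A^1$-invariance. A basic feature of $\DM$ has been missing from their theory, namely the homotopy $t$-structure. We construct it here. The model is the following result, in which $\NST$ denotes the category of Nisnevich sheaves with transfers over the base field $k$.

\begin{theorem}[{Voevodsky \cite[\S\S3.1, 3.2]{Vo}}]\label{T1}
If $k$ is perfect, the subcategory $\DM\subset D(\NST)$ of $\A^1$-local complexes is stable under truncation.
\end{theorem}

A \emph{modulus pair} $M=(\ol M,M^\infty)$ is a separated $k$-scheme of finite type with an effective Cartier divisor whose complement $M^\circ$ is smooth. Modulus pairs form a tensor category $\ulMCor$, and those with $\ol M$ proper form a full subcategory $\MCor$. The corresponding categories of Nisnevich sheaves with transfers are written $\ulMNST$ and $\MNST$. The r\^ole of the affine line is played by the cube $\bcube=(\P^1,\infty)$. We also put $\bcube^{(d)}=(\P^1,d\cdot\infty)$ for $d\ge1$.

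\begin{Definition}\label{D1}
An object $G$ of $D(\ulMNST)$ (resp.\ $D(\MNST)$) is \emph{$\bcube$-local} if
\[\Hom(\Ztr(M),G[i])\to\Hom(\Ztr(M\otimes\bcube),G[i])\]
is bijective for all $i\in\Z$ and all $M$ in $\ulMCor$ (resp.\ $\MCor$). A sheaf is \emph{strictly $\bcube$-invariant} if it is $\bcube$-local as a complex.
\end{Definition}

By \cite[\S\S3--5]{III}, the categories of motives $\ulMDM$ and $\MDM$ are equivalent to the full subcategories of $\bcube$-local objects. We identify them with these subcategories.

\begin{Definition}\label{D2}
A modulus pair $M$ is \emph{log smooth} if, Zariski locally, there is an \'etale map $\ol M\to\A^n$ such that $M^\infty$ is the pull-back of the divisor of a monomial. We say that $k$ satisfies (RS) if every modulus pair $M$ becomes log smooth after a proper modification of $\ol M$ which is an isomorphism over $M^\circ$.
\end{Definition}

Fields of characteristic $0$ satisfy (RS) \cite{Hi}. Here is our main result.

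\begin{theorem}[see Theorems \ref{t:nonproper}, \ref{t:proper} and Corollaries \ref{c:heart}, \ref{c:cons}]\label{T2}
Assume that $k$ satisfies \textup{(RS)}.
\begin{itemize}
\item[\rm(1)] The subcategories $\ulMDM\subset D(\ulMNST)$ and $\MDM\subset D(\MNST)$ are stable under truncation. They therefore inherit $t$-structures, whose hearts consist of the strictly $\bcube$-invariant sheaves.
\item[\rm(2)] In both cases, a complex is $\bcube$-local if and only if its cohomology sheaves are strictly $\bcube$-invariant. Such sheaves are stable under kernels, cokernels, extensions and direct sums, and form a Grothendieck category.
\item[\rm(3)] On $\ulMDM$, the functors $R\Gamma(\bcube^{(d)}_K,-)$, for $K$ a function field and $d\ge1$, are $t$-exact and jointly conservative. In particular, $\ulMDM$ is generated by the motives of the pairs $(X,\emptyset)\otimes\bcube^{(d)}$.
\end{itemize}
\end{theorem}

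In positive characteristic we do not prove Theorem \ref{T2} without (RS). Proofs of resolution have recently been announced (see \cite{PS} and Remark 2 there), but we make no use of them. The hypothesis serves only to pass from log smooth pairs to all pairs. The core of the paper is the next statement, which needs no hypothesis. Write $L:D(\ulMNST)\to\ulMDM$ for the left adjoint of the inclusion.

\begin{theorem}[see Theorem \ref{t:conn}]\label{T3}
Let $k$ be any field, and let $G\in D(\ulMNST)$ have no cohomology sheaves in positive degrees. For every log smooth $M$, every $x\in\ol M$ and every $i>0$,
\[\colim_{U\ni x}\Hom\bigl(\Ztr(U,M^\infty|_U),LG[i]\bigr)=0,\]
where $U$ runs through the Zariski neighbourhoods of $x$.
\end{theorem}

The groups $\Ext^i(\Ztr(M),F)$ are computed in \cite{I,II} as a direct limit of Nisnevich cohomology groups over all modifications of $M$. It is asked in \cite[Question 1]{I} whether the limit can be dropped for log smooth $M$, when $F$ is $\bcube$-invariant and comes from proper pairs. This fails in general, which leaves the problem of finding the sheaves for which it holds; see the discussion of \cite[Question 1.16]{OR}. Theorem \ref{T3} shows that it holds for every sheaf which is a motive.

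\begin{theorem}[see Theorems \ref{t:ext} and \ref{t:purity}]\label{T4}
Let $k$ be any field, let $F\in\ulMNST$ be strictly $\bcube$-invariant and let $M$ be log smooth. Write $F_M$ for the sheaf induced by $F$ on $\ol M$.
\begin{itemize}
\item[\rm(1)] For all $i$,
$H^i_\Zar(\ol M,F_M)\simeq H^i_\Nis(\ol M,F_M)\simeq\Ext^i_{\ulMNST}(\Ztr(M),F)$.
\item[\rm(2)] Suppose that $k$ is perfect. If $x\in\ol M$ has codimension $c$, then $H^i_x(\ol M,F_M)=0$ for $i\ne c-1,c$. If $F$ is semipure, then $F_M$ has a Gersten resolution.
\end{itemize}
\end{theorem}

There are two classical routes to Theorem \ref{T1}, and neither carries over. Voevodsky shows that homotopy invariant sheaves with transfers are strictly invariant, so that motives are computed by the Suslin complex. The search for an analogue heads the list of problems in \cite[Introduction]{III}. For $\ulMDM$ the literal analogue is false.

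\begin{theorem}[see Theorem \ref{t:line}]\label{T5}
In characteristic $0$, the sheaf $\Ztr(\A^1,\emptyset)$ is $\bcube$-invariant but not strictly $\bcube$-invariant. The group $\Hom(\Z,L\Ztr(\A^1,\emptyset))$ is not generated by $0$-cycles.
\end{theorem}

Morel \cite{Mo} instead proves connectivity at generic points, and then shows that every stalk injects into a generic one. Ayoub \cite{Ay} adapted this to $\P^1$-localisation. Binda and Merici \cite{BM} adapted it to logarithmic motives, where divisors have no multiplicities; theirs is the closest earlier result to Theorem \ref{T2}. With multiplicities the injectivity fails. For instance, in characteristic $0$ the quotient of the sheaf $(X,D)\mapsto\Gamma(X,\sO(D-D_{\mathrm{red}}))$ of \cite{KM} by $(X,D)\mapsto\Gamma(X,\sO)$ is a non-zero motive which vanishes on all smooth schemes. Earlier results with multiplicities concern special classes of sheaves. Saito proved cube invariance of cohomology and purity for semipure $\bcube$-invariant sheaves coming from proper pairs \cite{Sa}, and blow-up invariance was established in various cases in \cite{BRS,KM,Ko,KMS}.

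We use Morel's method only for empty modulus (\S\S\ref{s:L}, \ref{s:smooth}), and reach the modulus in three steps. A dimension estimate compares $\bcube^{(d)}$ with $\bcube$ (\S\ref{s:weak}). The key step then passes from one variable to any monomial modulus on $\A^r$: blowing up the origin of the plane turns the multiplicities $(a,b)$ into $(a,a+b)$, so one can run Euclid's algorithm on them (\S\ref{s:euclid}). Finally we remove the components of a log smooth modulus one at a time (\S\ref{s:proof}). The proper case follows thanks to the exactness of $\tau^\Nis$, one of the main results of \cite{II}.

\subsection*{Notation and conventions}
The field $k$ is arbitrary unless stated otherwise. We denote by $\Sm$ the category of smooth separated $k$-schemes of finite type, and identify $X\in\Sm$ with $(X,\emptyset)$. A \emph{function field} is the field $k(X)$ of a connected $X\in\Sm$. Complexes are cohomological and unbounded. A complex is \emph{connective} if its cohomology vanishes in degrees $>0$. Truncation is written $t_{\le0}$, and $\N$ contains $0$.

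\section{Review of sheaves on modulus pairs}

\subsection{Modulus pairs}

We recall some facts from \cite[\S1]{I} and \cite[\S2.1]{III}. For a modulus pair $M$, the scheme $\ol M$ is reduced and $M^\circ$ is dense in it. A morphism of schemes $f:\ol N\to\ol M$ with $f(N^\circ)\subset M^\circ$ and $N^\infty\ge f^*M^\infty$ defines a morphism $N\to M$ in $\ulMCor$, called \emph{ambient}. It belongs to the class $\Sig$ if $f$ is proper, $N^\circ\iso M^\circ$ and $N^\infty=f^*M^\infty$. Morphisms in $\Sig$ are \emph{invertible} in $\ulMCor$, and $\Sig\downarrow M$ is cofiltered. The tensor product is
\[M\otimes N=(\ol M\times\ol N,\ M^\infty\times\ol N+\ol M\times N^\infty).\]
For $a=(a_1,\dots,a_r)\in\N^r$ we put
\[\A(a)=(\A^r,\Div(t_1^{a_1}\cdots t_r^{a_r}))=\A(a_1)\otimes\dots\otimes\A(a_r).\]

An \emph{elementary square} $(W,U,V,M)$ is given by an open subset $\ol U\subset\ol M$ and an \'etale map $\ol V\to\ol M$ which is an isomorphism over $(\ol M-\ol U)_{\mathrm{red}}$. Here $\ol W=\ol U\times_{\ol M}\ol V$, and all divisors are pulled back from $M^\infty$. The functor $-\otimes N$ preserves elementary squares.

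\subsection{Sheaves}

Let $\ulMPST$ be the category of additive presheaves on $\ulMCor$. For $F\in\ulMPST$, let $F_M$ be the presheaf $U\mapsto F(U,M^\infty|_U)$ on \'etale $\ol M$-schemes. Then $F\in\ulMNST$ if every $F_M$ is a Nisnevich sheaf. The representable presheaves $\Ztr(M)$ are sheaves.

\begin{thm}\label{t:recall}\
\begin{itemize}
\item[\rm(1)] \cite[Theorem 2]{I}. Sheafification $\ua:\ulMPST\to\ulMNST$ is exact, and $(\ua F)(M)=\colim_{N\in\Sig\downarrow M}(F_N)_\Nis(\ol N)$.
\item[\rm(2)] \cite[Theorem 4.5.7]{I}. An elementary square yields an exact sequence of sheaves
\[0\to\Ztr(W)\to\Ztr(U)\oplus\Ztr(V)\to\Ztr(M)\to0.\]
\item[\rm(3)] \cite[Proposition 7.4.2]{II}. For a complex $G$ in $\ulMNST$ there are isomorphisms, natural for ambient morphisms,
\[\colim_{N\in\Sig\downarrow M}\bH^i_\Nis(\ol N,G_N)\simeq\Hom_{D(\ulMNST)}(\Ztr(M),G[i]).\]
\item[\rm(4)] \cite[Theorem 2, Corollary 5.5.1, Theorem 7.5.1]{II}. Restriction to proper pairs commutes with sheafification and defines an exact functor $\tau^\Nis:\ulMNST\to\MNST$. It has an exact left adjoint $\tau_\Nis$, which sends $\Ztr(M)$ to $\Ztr(M)$. These functors induce an adjunction on derived categories, whose unit is an isomorphism.
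\item[\rm(5)] \cite[Proposition 7.1.1]{II}. The objects $\Ztr(M)$ are compact in $D(\ulMNST)$ and, for $M$ proper, in $D(\MNST)$.
\end{itemize}
\end{thm}

\subsection{Excisive complexes}

\begin{defn}
A complex $E$ in $\ulMPST$ is \emph{excisive} if, for every elementary square, the total complex of $E(M)\to E(U)\oplus E(V)\to E(W)$ is acyclic. It is \emph{local} if, in addition, $E(M)\to E(M\otimes\bcube)$ is a quasi-isomorphism for all $M$.
\end{defn}

\begin{lemma}\label{l:exc}\
\begin{itemize}
\item[\rm(1)] Homotopically injective complexes in $\ulMNST$ are excisive. Hence every object of $D(\ulMNST)$ has the form $\ua E$ with $E$ excisive.
\item[\rm(2)] If $E$ is excisive, $H^iE(M)$ is the $i$-th hypercohomology group of $\ol M$ with values in the sheafification of $E_M$, for both the Zariski and the Nisnevich topology.
\item[\rm(3)] If $E$ is excisive, $H^iE(M)\iso\Hom_{D(\ulMNST)}(\Ztr(M),\ua E[i])$. In particular, $E$ is local if and only if $\ua E$ is $\bcube$-local.
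\end{itemize}
\end{lemma}

\begin{proof}
(1) follows from Theorem \ref{t:recall} (2). (2) is the descent theorem of Brown--Gersten and Morel--Voevodsky; see \cite[\S3]{CHSW} for unbounded complexes.

(3) is contained in \cite[\S4]{III}; we recall why. Let $\ua E\to J$ be a homotopically injective resolution. The cone $C$ of $E\to J$ is excisive, and each presheaf $P=H^q(C)$ satisfies $\ua P=0$. The group $\colim_NH^p(\ol N,(P_N)_\Nis)$ is the $p$-th cohomology group of $M$ with values in $\ua P$ \cite[proof of Proposition 7.3.2]{II}, so it is $0$. By (2), the groups $H^p(\ol N,(H^q(C)_N)_\Nis)$ form a spectral sequence, concentrated in $0\le p\le\dim\ol M$, with abutment $H^{p+q}C(N)=H^{p+q}C(M)$. In the limit over $N$ we find that $C(M)$ is acyclic.
\end{proof}

\begin{nota}
Let $E$ be a complex in $\ulMPST$. For a modulus pair $N$, put $E^N(M)=E(M\otimes N)$. For a function field $K=k(X)$ and a point $x\in\ol M$, put
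\[E(K)=\colim_{\emptyset\ne U\subset X}E(U),\qquad E(M_x)=\colim_{x\in U\subset\ol M}E(U,M^\infty|_U),\]
with $U$ open. We call $E$ \emph{generically connective} if $E(K)$ is connective for every function field $K$. When $E$ is excisive, $E^N(K)$ is what was written $R\Gamma(N_K,\ua E)$ in the introduction.
\end{nota}

Excisive complexes are stable under cones, direct summands, filtered colimits and $E\mapsto E^N$. So are local complexes.

\section{The localisation functor}

\subsection{A formula for $L$}\label{s:L}

We use the cubical version of Morel's construction \cite[\S4.2]{Mo}; the derived Suslin complex of \cite{III} is an alternative. Let $i_0,i_1$ be the points $0,1$ of $\bcube$. Multiplication $(s,t)\mapsto st$ defines a morphism $\mu:\bcube\otimes\bcube\to\bcube$ \cite[\S5]{III}, because the pole order of $st$ at any valuation is at most the sum of those of $s$ and $t$.

For a complex $E$ in $\ulMPST$, put
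\[E^I=\Ker(i_0^*:E^\bcube\to E),\qquad\Phi E=\Cone(i_1^*:E^I\to E),\]
\[LE=\colim\,(E\to\Phi E\to\Phi^2E\to\cdots).\]
We have $E^\bcube=E\oplus E^I$, so $(-)^I$ is exact and commutes with colimits. Let $E^{I,m}$ be the result of applying it $m$ times. This is a direct summand of $E^{\bcube^{\otimes m}}$. From the exact sequences $0\to E\to\Phi E\to E^I[1]\to0$ we get by induction:
\begin{equation}\label{e:fil}
\text{$\Phi^nE$ has a finite filtration with quotients of the form $E^{I,m}[m]$.}
\end{equation}

\begin{prop}\label{p:L}
If $E$ is excisive, then $LE$ is local, and $\ua E\to\ua LE$ is universal among morphisms from $\ua E$ to $\bcube$-local objects.
\end{prop}

\begin{proof}
Clearly $LE$ is excisive. For any complex $E'$, the map $\mu^*:E'^I\to(E'^I)^I$ is a section of evaluation at $1$ in either variable. As $(\Phi E')^I$ is the cone of one of these evaluations, $E'^I\to(\Phi E')^I$ is zero on cohomology. Taking $E'=\Phi^nE$, we see that $(LE)^I$ is acyclic. Thus $LE$ is local.

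Let $J$ be a homotopically injective complex in $\ulMNST$ which is local. A morphism $\ua(E'^I)\to J$ in the derived category comes from a map of complexes $f:E'^I\to J$. Since $f=i_1^*\circ f^I\circ\mu^*$, it factors through the acyclic complex $J^I$, so the morphism is zero. The same holds for the shifts of $J$. Hence $\Hom(\ua\Phi^{n+1}E,J[i])\iso\Hom(\ua\Phi^nE,J[i])$ for all $n$ and $i$. We conclude because $\ua LE$ is the homotopy colimit of the $\ua\Phi^nE$.
\end{proof}

\subsection{Connectivity on $\bcube^{(d)}$}\label{s:weak}

Part (2) of the next lemma says that raising multiplicities creates no new cohomology in top degree. An argument of this kind is used on the projective line in \cite[\S3]{Ko}.

\begin{lemma}\label{l:dim}
Let $E$ be excisive with $\ua E$ connective, and let $K$ be a function field. Let $N=(\ol N,D)$ be a modulus pair with $\dim\ol N=n$.
\begin{itemize}
\item[\rm(1)] $H^iE^N(K)=0$ for $i>n$.
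\item[\rm(2)] Let $N'=(\ol N,D')$ with $D'\ge D$ and $|D'|=|D|$. Then $H^nE^N(K)\to H^nE^{N'}(K)$ is surjective.
\end{itemize}
\end{lemma}

\begin{proof}
Put $G=t_{\le0}\ua E$, a complex of sheaves in degrees $\le0$ which is quasi-isomorphic to $\ua E$. Let $N'$ be as in (2), possibly equal to $N$, and let $\alpha\in H^iE(U\otimes N')$ with $k(U)=K$. By Lemma \ref{l:exc} (3) and Theorem \ref{t:recall} (3), $\alpha$ comes from $\bH^i_\Nis(Y,G_{(Y,D')})$ for some $(Y,D')\to U\otimes N'$ in $\Sig$. We keep the letters $D,D'$ for the pull-backs to $Y$. As the supports agree, $(Y,D)\to U\otimes N$ is also in $\Sig$.

Let $Y_K$ be the generic fibre of $Y\to U$. It contains $N^\circ_K$ as a dense open subset. So $\dim Y_K=n$, and $B=Y_K-N^\circ_K$ has dimension $\le n-1$. Let $\mathcal G\to\mathcal G'$ be the pull-back of $G_{(Y,D)}\to G_{(Y,D')}$ to $(Y_K)_\Nis$. Nisnevich cohomological dimension is bounded by Krull dimension. By continuity, the hypercohomology of $\mathcal G$ and $\mathcal G'$ is therefore the direct limit of the corresponding groups on $Y$ as $U$ shrinks.

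If $i>n$, then $\bH^i(Y_K,\mathcal G')=0$, which gives (1). The cone $\mathcal C$ of $\mathcal G\to\mathcal G'$ lies in degrees $\le0$ and is acyclic on $N^\circ_K$. Its cohomology sheaves are thus direct images from $B$, and $\bH^n(Y_K,\mathcal C)=0$. Hence $\bH^n(Y_K,\mathcal G)\to\bH^n(Y_K,\mathcal G')$ is onto, which gives (2).
\end{proof}

\begin{prop}\label{p:weak}
Let $E$ be excisive with $\ua E$ connective. Then $(LE)^{\bcube^{(d)}}$ is generically connective for all $d\ge1$.
\end{prop}

\begin{proof}
Fix $K$. By Lemma \ref{l:dim} (1), each $E^{I,m}[m](K)$ is connective. By \eqref{e:fil}, so is $LE(K)$, and hence so is the quasi-isomorphic complex $(LE)^\bcube(K)$.

For a complex $E'$, put $Q(E')=\Cone(E'^{\bcube}(K)\to E'^{\bcube^{(d)}}(K))$. The functor $Q$ is exact and commutes with filtered colimits. Apply Lemma \ref{l:dim} to
\[N=\bcube\otimes\bcube^{\otimes m},\qquad N'=\bcube^{(d)}\otimes\bcube^{\otimes m},\qquad n=m+1.\]
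It shows that $Q(E^{\bcube^{\otimes m}})$ has no cohomology in degrees $>m$. Thus $Q(E^{I,m}[m])$ is connective, and so is $Q(LE)$ by \eqref{e:fil}. The triangle $(LE)^\bcube(K)\to(LE)^{\bcube^{(d)}}(K)\to Q(LE)$ gives the result.
\end{proof}

\section{Local complexes on smooth schemes}\label{s:smooth}

In this section $E$ is a local complex. The arguments are the standard ones of \cite{CTHK}, used in the same way in \cite{Ay,BM}.

\subsection{Injectivity}

\begin{prop}\label{p:inj}
Let $X\in\Sm$ be connected and let $x\in X$. Then $H^iE(X_x)\to H^iE(k(X))$ is injective for all $i$.
\end{prop}

\begin{proof}
After shrinking $X$, an element of the kernel is represented by $\alpha\in H^iE(X)$ vanishing outside a closed subset $Z\ne X$. We may assume $x\in Z$. We apply Gabber's presentation lemma (\cite[Theorem 3.1.1]{CTHK}, and \cite{HK} for finite $k$). After shrinking $X$ around $x$, it gives $V\in\Sm$ and an \'etale map $f:X\to V\times\A^1$ such that $f|_Z$ is a closed immersion, $f^{-1}(f(Z))=Z$, and $Z$ is finite over $V$.

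Then $f(Z)$ is closed in $V\times\P^1$, and $X$ and $V\times\P^1-f(Z)$ form an elementary square over $V\times\P^1$. So $\alpha$ is the pull-back of a class $\beta\in H^iE(V\times\P^1)$ which vanishes outside $f(Z)$. In particular $i_\infty^*\beta=0$.

The pair $(\P^1,1)$ is isomorphic to $\bcube$, and both $0$ and $\infty$ lie in its interior. Pulling $\beta$ back to $V\otimes(\P^1,1)$, we get $i_0^*\beta=i_\infty^*\beta=0$. Since $i_0^*:H^iE(V\otimes\bcube)\to H^iE(V)$ is bijective, $\beta$ vanishes on $V\otimes\bcube$. The morphism $X\to V\times\P^1$ factors through $V\otimes\bcube$, so $\alpha=0$.
\end{proof}

\begin{cor}\label{c:lower}
Suppose that $H^iE(K)=0$ for all $i<n$ and all function fields $K$. Then $H^iE(X)=0$ for $i<n$ and $X\in\Sm$, and $H^nE(X)\to H^nE(U)$ is injective for every dense open $U\subset X$.
\end{cor}

\begin{proof}
Let $\mathcal H^i$ be the Zariski cohomology sheaves of $E_X$. By Proposition \ref{p:inj}, they vanish for $i<n$, and a section of $\mathcal H^n$ is determined by its generic germs. Lemma \ref{l:exc} (2) gives $H^iE(X)=0$ for $i<n$ and $H^nE(X)=\Gamma(X,\mathcal H^n)$.
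\end{proof}

\subsection{Open subsets of the line}

\begin{lemma}\label{l:line}
If $E$ is generically connective, so are $E^{\A^1}$ and $E^{\Gm}$.
\end{lemma}

\begin{proof}
Let $W$ be $\A^1$ or $\Gm$, and let $\alpha\in H^iE(U\times W)$ with $U\in\Sm$ connected and $i>0$. By hypothesis, $\alpha$ vanishes outside a closed subset $Z\ne U\times W$. The generic fibre of $Z$ over $U$ is finite. After shrinking $U$, we may thus assume that $Z$ is closed in $U\times\P^1$. Use the Mayer--Vietoris sequence of $U\otimes\bcube$ for the open subsets $U\times W$ and $U\times\P^1-Z$. It shows that $\alpha$ comes from $H^iE(U\otimes\bcube)=H^iE(U)$. Hence $\alpha$ vanishes after shrinking $U$ again.
\end{proof}

\section{The connectivity theorem}

\subsection{Main result}

\begin{thm}\label{t:crit}
Let $E$ be a local complex such that $E^{\bcube^{(d)}}$ is generically connective for all $d\ge1$. Then $E(M_x)$ is connective for every log smooth $M$ and every $x\in\ol M$.
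\end{thm}

This is proved in \S\ref{s:proof}. Together with Propositions \ref{p:L} and \ref{p:weak} it yields the following theorem, which is Theorem \ref{T3} by Lemma \ref{l:exc}.

\begin{thm}\label{t:conn}
Let $E$ be excisive with $\ua E$ connective. Then $LE(M_x)$ is connective for every log smooth $M$ and every $x\in\ol M$.\qed
\end{thm}

\subsection{Euclid's algorithm}\label{s:euclid}

\begin{lemma}\label{l:blow}
Let $a\in\N^r$ with $r\ge2$ and $0<a_1\le a_2$. Put
\[b=(a_1,a_2-a_1,a_3,\dots,a_r),\quad a'=(a_2,a_2-a_1,a_3,\dots,a_r),\quad\hat a=(a_2,\dots,a_r).\]
There is a morphism $Y\to\A(b)$ in $\Sig$ such that $Y$ is the union of two open subsets isomorphic to $\A(a)$ and $\A(a')$, with intersection $\Gm\otimes\A(\hat a)$. The fibre over the origin consists of the origins of the two charts and of the subset $\Gm\times\{0\}$ of their intersection.
\end{lemma}

\begin{proof}
Blow up $\{t_1=t_2=0\}$ and pull back the modulus. The centre lies in the modulus since $a_1>0$, so the blow-up is in $\Sig$. On the chart $(t_1,t_2)=(uv,v)$ we have $t_1^{a_1}t_2^{a_2-a_1}=u^{a_1}v^{a_2}$. On the chart $(t_1,t_2)=(u',u'v')$ this monomial is $u'^{a_2}v'^{a_2-a_1}$. The intersection is $\{u\ne0\}$. The fibre over the origin is given by $v=t_3=\dots=t_r=0$ in the first chart and by $u'=t_3=\dots=t_r=0$ in the second.
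\end{proof}

\begin{prop}\label{p:euclid}
Let $E$ be as in Theorem \ref{t:crit}. Then $E^{\A(a)}$ is generically connective for all $r\ge0$ and all $a\in\N^r$.
\end{prop}

\begin{proof}
We use induction on $r$ and, for fixed $r$, on $\sum a_j$. The case $r=0$ is the hypothesis for $d=1$. If some $a_j$ is $0$, apply Lemma \ref{l:line} to the local complex obtained by omitting the $j$-th factor. So assume that all $a_j$ are positive, and fix $K$ and $i>0$.

Let $r=1$ and $a=(d)$. The pair $(\P^1,d\cdot0)\simeq\bcube^{(d)}$ is covered by $\A(d)$ and $\A^1$, with intersection $\Gm$. In the exact sequence
\[H^iE^{\bcube^{(d)}}(K)\to H^iE^{\A(d)}(K)\oplus H^iE^{\A^1}(K)\to H^iE^{\Gm}(K),\]
the first term vanishes by hypothesis and the last by Lemma \ref{l:line}.

Let $r\ge2$. We may permute the variables so that $a_1\le a_2$. Since $Y\to\A(b)$ is invertible in $\ulMCor$, Lemma \ref{l:blow} gives an exact sequence
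\[H^iE^{\A(b)}(K)\to H^iE^{\A(a)}(K)\oplus H^iE^{\A(a')}(K)\to H^i(E^{\A(\hat a)})^{\Gm}(K).\]
The first term vanishes because $\sum b_j<\sum a_j$. The last one vanishes by induction on $r$ and Lemma \ref{l:line}.
\end{proof}

\subsection{Tubular neighbourhoods}\label{s:tube}

We recall a construction from the proof of homotopy purity in \cite[\S3.2]{MV}. Let $X\to\A^{n-c}\times\A^c$ be \'etale, and let $Z$ be the inverse image of $\A^{n-c}\times\{0\}$. Then $Z\times\A^c$ is also \'etale over $\A^n$. The part of $X\times_{\A^n}(Z\times\A^c)$ above $\A^{n-c}\times\{0\}$ is $Z\times_{\A^{n-c}}Z$, in which the diagonal is open and closed. Removing the complement of this diagonal, we get \'etale maps over $\A^n$
\begin{equation}\label{e:tube}
X\longleftarrow X'\longrightarrow Z\times\A^c,
\end{equation}
which are isomorphisms over $Z$ and over $Z\times\{0\}$ respectively. Each of them defines an elementary square, for any modulus pulled back from $\A^n$. The construction is functorial for open subsets of $X$.

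\subsection{Proof of Theorem \ref{t:crit}}\label{s:proof}

Let $\mathcal E$ be the class of local complexes $E$ such that all $E^{\A(a)}$ are generically connective. By Proposition \ref{p:euclid}, it suffices to prove the conclusion for every $E\in\mathcal E$. The class $\mathcal E$ is stable under cones and under $E\mapsto E^{\A(d)}$ for $d\ge0$.

We may assume that $M=(X,D)$, where $X\to\A^n$ is \'etale and $D$ is the pull-back of $\Div(t_1^{a_1}\cdots t_n^{a_n})$. We use induction on the number of non-zero $a_j$, for all $E\in\mathcal E$ at once. If this number is $0$, apply Proposition \ref{p:inj}.

Otherwise, say $d=a_n>0$. Put $Z=\{t_n=0\}\subset X$ and $D'=D-dZ$. If $x\notin Z$, then $D=D'$ near $x$ and we are done by induction. Suppose that $x\in Z$, and put
\[C=\Cone(E^{\A(0)}\to E^{\A(d)})\in\mathcal E.\]
For $T$ \'etale over $\A^n$, let $Q(T)$ be the cone of $E(T,D')\to E(T,D)$, where the divisors are defined by the same monomials as on $X$. Then $Q$ sends elementary Nisnevich squares to homotopy cartesian squares, and $Q(T)$ is acyclic if $t_n$ is invertible on $T$. So \eqref{e:tube}, with $c=1$, gives quasi-isomorphisms
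\[Q(X)\to Q(X')\leftarrow Q(Z\times\A^1)=C(Z,D'|_Z).\]
Passing to the limit over the neighbourhoods of $x$, we obtain exact sequences
\[H^iE((X,D')_x)\to H^iE((X,D)_x)\to H^iC((Z,D'|_Z)_x).\]
For $i>0$ the outer terms vanish by induction, applied to $E$ and to $C$.\qed

\section{The homotopy $t$-structure}

\subsection{The case of $\ulMDM$}

\begin{lemma}\label{l:RS}
Assume \textup{(RS)}. Let $E$ be a complex in $\ulMPST$ such that $E(M_x)$ is connective for all log smooth $M$ and all $x\in\ol M$. Then $\ua E$ is connective.
\end{lemma}

\begin{proof}
Let $P=H^i(E)$ with $i>0$. If $N$ is log smooth, so is every \'etale $\ol N$-scheme with the induced modulus. Hence $(P_N)_\Nis=0$. By (RS), such $N$ are cofinal in $\Sig\downarrow M$ for any $M$. Thus $\ua P=0$ by Theorem \ref{t:recall} (1).
\end{proof}

\begin{thm}\label{t:nonproper}
Assume \textup{(RS)}. The functor $L$ preserves connective objects of $D(\ulMNST)$, and $\ulMDM$ is stable under truncation.
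\end{thm}

\begin{proof}
The first claim follows from Theorem \ref{t:conn} and Lemma \ref{l:RS}. For $G\in\ulMDM$, the morphism $t_{\le0}G\to G$ factors through $Lt_{\le0}G$, which is $\bcube$-local and connective. Now apply Lemma \ref{l:retract}.
\end{proof}

\subsection{From $\ulMDM$ to $\MDM$}

\begin{thm}\label{t:proper}
Assume \textup{(RS)}. Then $\MDM$ is stable under truncation in $D(\MNST)$.
\end{thm}

\begin{proof}
Consider the endofunctor $R=\tau^\Nis L\tau_\Nis$ of $D(\MNST)$, with its natural morphism $\eta_G:G\to RG$. By adjunction, $RG$ is $\bcube$-local. As $\tau_\Nis$ and $\tau^\Nis$ are exact, Theorem \ref{t:nonproper} shows that $R$ preserves connective objects.

We claim that $\eta_G$ is invertible if $G\in\MDM$. Write $\tau_\Nis G=\ua E$ with $E$ excisive. For $M$ proper, $H^iE(M)=\Hom(\Ztr(M),G[i])$ by Theorem \ref{t:recall} (4) and Lemma \ref{l:exc} (3). Hence $E^I$ is acyclic on proper pairs, and $E\to\Phi E$ is a quasi-isomorphism on proper pairs. Since $\bcube$ is proper, $(\Phi E)^I$ is again acyclic on proper pairs. By induction, $E\to LE$ is a quasi-isomorphism on proper pairs. Restriction commutes with sheafification, so $G\simeq\tau^\Nis\ua E\to\tau^\Nis\ua LE$ is invertible, as claimed.

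It follows that $t_{\le0}G\to G$ factors as $t_{\le0}G\to Rt_{\le0}G\to RG\simeq G$. Lemma \ref{l:retract} applies again.
\end{proof}

\subsection{The hearts}

\begin{cor}\label{c:heart}
Assume \textup{(RS)}. In $D(\ulMNST)$ and in $D(\MNST)$, a complex is $\bcube$-local if and only if its cohomology sheaves are strictly $\bcube$-invariant. These sheaves are stable under kernels, cokernels, extensions and direct sums, and form a Grothendieck category.
\end{cor}

\begin{proof}
The implication ``only if'', and the stability under kernels, cokernels and extensions, follow from Theorems \ref{t:nonproper} and \ref{t:proper}. By Theorem \ref{t:recall} (3) and (4), $\Hom(\Ztr(M),G[i])$ vanishes if $G$ is concentrated in degrees $>i$, or in degrees $<i-\dim\ol M$. For given $M$ and $i$, the map of Definition \ref{D1} is therefore unchanged when $G$ is replaced by a suitable bounded truncation. This gives ``if''.

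Stability under direct sums follows from Theorem \ref{t:recall} (5). Thus colimits in the heart are computed as sheaves, and filtered ones are exact. The motive of $M$ is connective, since the left adjoint of a $t$-exact functor is right $t$-exact. Its $H^0$ corepresents $F\mapsto F(M)$ on the heart, and these objects generate.
\end{proof}

\begin{cor}\label{c:cons}
Assume \textup{(RS)}. The functors $R\Gamma(\bcube^{(d)}_K,-)$ on $\ulMDM$ are $t$-exact and jointly conservative. The objects $L\Ztr(X\otimes\bcube^{(d)})$, for $X\in\Sm$ and $d\ge1$, are compact generators of $\ulMDM$.
\end{cor}

\begin{proof}
Left $t$-exactness is clear, and right $t$-exactness is Proposition \ref{p:weak}. Suppose that all these functors vanish on $G$. By Theorem \ref{t:crit} and Lemma \ref{l:RS}, every shift of $G$ is connective, so $G=0$. This implies the last claim, compactness being a consequence of Theorem \ref{t:recall} (5).
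\end{proof}

Without (RS) one still has a weaker statement.

\begin{prop}
Over any field, $\ulMDM$ has a $t$-structure whose non-negative part is $\ulMDM\cap D^{\ge0}(\ulMNST)$. The stalk functors $\ua E\mapsto E(M_x)$, for $E$ local and $M$ log smooth, are $t$-exact for it.
\end{prop}

\begin{proof}
Take the $t$-structure generated by the compact objects $L\Ztr(N)$ \cite[Theorem A.1]{AJS}. Its non-negative part is as stated, so the stalk functors are left $t$-exact. Its non-positive part is generated by the $L\Ztr(N)[n]$, $n\ge0$, under sums and extensions. The stalk functors commute with sums, so they are right $t$-exact by Theorem \ref{t:conn}.
\end{proof}

\subsection{Relation with $\NST$}

Suppose that $k$ is perfect and satisfies (RS). Consider the exact functors $\omega_\Nis:\MNST\rightleftarrows\NST:\omega^\Nis$ of \cite[Theorem 3]{II}. By \cite[Theorem 6.3.2 (1)]{II} and Voevodsky's strict invariance theorem, $\omega^\Nis$ embeds the heart of $\DM$ into that of $\MDM$. In the other direction, $\omega_\Nis$ sends $\bcube$-invariant sheaves to reciprocity sheaves in the sense of \cite{KSY}. By Theorem \ref{t:proper}, the functors $G\mapsto\omega_\Nis H^i(G)$ thus form a cohomological functor from $\MDM$ to reciprocity sheaves.

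\section{Cohomology of strictly $\bcube$-invariant sheaves}

We no longer assume (RS). In this section $F\in\ulMNST$ is strictly $\bcube$-invariant, and $F\to J$ is an injective resolution. The complex $J$ is local.

\subsection{Removing the limit}

\begin{thm}\label{t:ext}
For $M$ log smooth and all $i$, the natural maps
\[H^i_\Zar(\ol M,F_M)\to H^i_\Nis(\ol M,F_M)\to\Ext^i_{\ulMNST}(\Ztr(M),F)\]
are bijective. If $f:N\to M$ is in $\Sig$ and $N$ is also log smooth, then $F_M\iso Rf_*F_N$ in both topologies.
\end{thm}

\begin{proof}
As $J$ is local, $J\to LJ$ is a quasi-isomorphism of complexes of presheaves. By Theorem \ref{t:conn}, applied to all \'etale $\ol M$-schemes, $F_M\to J_M$ is a resolution for the Zariski and the Nisnevich topology. The first claim now follows from Lemma \ref{l:exc} (2). The second follows from the first, since $f$ and its \'etale base changes are invertible in $\ulMCor$.
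\end{proof}

\subsection{Purity}

For a local complex $E$ and $a\in\N^c$, let $E^{[a]}$ be the homotopy fibre of $E^{\A(a)}\to E^{\A(a)-\{0\}}$. It is local, and it computes cohomology with support at the origin.

\begin{lemma}\label{l:depth}
Let $e\in\Z$. Suppose that $H^iE^{[d]}(K)=0$ for all $i<e$, all $d\in\N$ and all function fields $K$. Then $H^iE^{[a]}(K)=0$ for all $K$, all $c\ge1$, all $a\in\N^c$ and all $i<e+c-1$.
\end{lemma}

\begin{proof}
We use induction on $c$, and then on $\sum a_j$. The case $c=1$ is the hypothesis. Let $c\ge2$, permute the variables so that $a_1$ is minimal, and put $E'=E^{[\hat a]}$ with $\hat a=(a_2,\dots,a_c)$. By induction, Corollary \ref{c:lower} applies to $E'$ with $n=e+c-2$. It shows that $E'^{\Gm}(K)$ has no cohomology in degrees $<n$, and that $E'^{[0]}(K)$ has none in degrees $\le n$.

If $a_1=0$, then $E^{[a]}\simeq E'^{[0]}$ by excision, and we are done. If $a_1>0$, use Lemma \ref{l:blow}. The blow-up is in $\Sig$, and so is its restriction over the complement of the origin. So $E^{[b]}$ computes the cohomology of $Y$ with support in the fibre over the origin. Removing the origins of the two charts gives a triangle
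\[E^{[a]}\oplus E^{[a']}\to E^{[b]}\to E'^{\Gm}.\]
For $i\le n$ we have $H^{i-1}E'^{\Gm}(K)=0$, and $H^iE^{[b]}(K)=0$ by induction. Hence $H^iE^{[a]}(K)=0$.
\end{proof}

Following \cite{Sa}, we call $F$ \emph{semipure} if $F(N)\to F(N^\circ)$ is injective for every modulus pair $N$.

\begin{thm}\label{t:purity}
Let $k$ be perfect, let $M$ be log smooth, and let $x\in\ol M$ have codimension $c$. The Zariski local cohomology group $H^i_x(\ol M,F_M)$ vanishes for $i\ne c-1,c$. If $F$ is semipure, it vanishes for $i\ne c$, and the Cousin complex
\[0\to F_M\to\bigoplus_{x\in\ol M^{(0)}}x_*H^0_x(\ol M,F_M)\to\bigoplus_{x\in\ol M^{(1)}}x_*H^1_x(\ol M,F_M)\to\cdots\]
is exact on $\ol M_\Zar$.
\end{thm}

\begin{proof}
Vanishing for $i>c$ holds for any sheaf, so we may assume $c\ge1$. The equations of the components of $|M^\infty|$ through $x$ extend to a regular system of parameters at $x$. Add lifts of a separating transcendence basis of $k(x)$. Near $x$ we get an \'etale map to $\A^{n-c}\times\A^c$ as in \S\ref{s:tube}. For this map $Z$ is the closure of $x$, and $M^\infty$ is pulled back from $\A(a)$ for some $a\in\N^c$. By Theorem \ref{t:ext} and excision along \eqref{e:tube},
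\[H^i_x(\ol M,F_M)\simeq H^iJ^{[a]}(k(x)).\]

Lemma \ref{l:depth} applies to $J$ with $e=0$. Moreover $H^0J^{[d]}(K)$ is the kernel of $F^{\A(d)}(K)\to F^{\Gm}(K)$. It vanishes for $d=0$ by Corollary \ref{c:lower}, and for $d>0$ if $F$ is semipure. In that case we may take $e=1$. The exactness of the Cousin complex then follows from \cite[Chapter IV, Proposition 2.6]{Ha}.
\end{proof}

\section{The motive of the affine line}

In this section $k$ has characteristic $0$.

\subsection{Power sums}

Let $\sO^+(M)\subset\sO(M^\circ)$ be the ring of regular functions on the normalisation of $\ol M$. It is stable under the usual transfers on $\sO$, which are given by traces. Indeed, the closure $\ol Z$ of a correspondence from $M$ to $N$ is proper over $\ol M$ by the definition of $\ulMCor$. A function in $\sO^+(N)$ is regular on the normalisation of $\ol Z$. It is therefore integral over $\sO_{\ol M}$, and so is its trace. As normalisation commutes with \'etale base change, $\sO^+\in\ulMNST$.

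The groups $H^i(X,\sO_X)$ are invariant under proper birational morphisms of smooth varieties \cite{Hi}. By Theorem \ref{t:recall} (3), $\Ext^i(\Ztr(M),\sO^+)=H^i(\ol M,\sO)$ for $M$ log smooth. Since every pair is isomorphic to a log smooth one, $\sO^+$ is strictly $\bcube$-invariant.

Let $x$ be the coordinate of $\A^1$. Each $x^n:\Ztr(\A^1)\to\sO^+$ extends to $L\Ztr(\A^1)$. Put $H^i(M)=\Hom(\Ztr(M),L\Ztr(\A^1)[i])$. We obtain maps
\[\phi:H^0(M)\to\prod_{n\ge0}\sO^+(M),\]
natural in $M$. They send the class of a function $f:X\to\A^1$ to $(f^n)_n$.

\subsection{Constant terms}

\begin{thm}\label{t:line}\
\begin{itemize}
\item[\rm(1)] For every $f\in k[z_1^{\pm1},\dots,z_r^{\pm1}]$, the sequence of constant terms of the powers $f^n$ lies in the image of $\phi:H^0(k)\to\prod_nk$.
\item[\rm(2)] The map from $0$-cycles on $\A^1$ to $H^0(k)$ is not surjective.
\item[\rm(3)] The sheaf $\Ztr(\A^1)$ is $\bcube$-invariant, but not strictly so.
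\end{itemize}
\end{thm}

\begin{proof}
(1) Let $X\in\Sm$ and $\alpha\in H^0(X\times\Gm)$. Write $\phi(\alpha)=\sum_jc_jz^j$; in each component this is a finite sum. By induction on $r$, it suffices to show that $c_0\in\phi(H^0(X))$.

The map $H^1(X\otimes\bcube)\to H^1(X\times\A^1)$ is injective, because its composite with $i_0^*$ is bijective. By Mayer--Vietoris, $\alpha=\alpha_++\alpha_-$, where $\alpha_+$ is defined on $X\times\A^1$ and $\alpha_-$ on $X\otimes(\P^1-\{0\},\infty)$. The components of $\phi(\alpha_\pm)$ are polynomials in $z^{\pm1}$. Hence
\[\phi(i_0^*\alpha_++i_1^*\alpha_-)=\sum_{j\le0}c_j.\]
Replacing $z$ by $z^{-1}$, we find that $\sum_{j\ge0}c_j$ is also in the image. Add these two elements and subtract $\phi(i_1^*\alpha)=\sum_jc_j$ to get $c_0$.

(2) The image of a $0$-cycle under $\phi$ is a sequence of power sums, so its generating series is rational. For $f=z+2+z^{-1}$, part (1) gives the series $\sum\binom{2n}{n}t^n=(1-4t)^{-1/2}$, which is not rational.

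(3) Let $M^\circ$ be connected. An elementary finite correspondence from $M^\circ$ to $\A^1$ is the zero locus of an irreducible monic polynomial. Its closure is proper over $\ol M$ exactly when the coefficients lie in $\sO^+(M)$. As $\sO^+(M\otimes\bcube)=\sO^+(M)$, the sheaf $\Ztr(\A^1)$ is $\bcube$-invariant. If it were strictly so, it would equal $L\Ztr(\A^1)$, contradicting (2).
\end{proof}

\begin{rk}
For $f=(z_1+2+z_1^{-1})(z_2+2+z_2^{-1})$ one gets $\sum\binom{2n}{n}^2t^n$, a period of the Legendre family. So the sheaf $H^0(L\Ztr(\A^1))$ of the heart contains classes whose generating series are transcendental.
\end{rk}

\appendix
\section{A categorical lemma}

\subsection{Inherited $t$-structures}

The following is the formal part of Morel's argument \cite[\S6.2]{Mo}.

\begin{lemma}\label{l:retract}
Let $\mathcal D$ be a triangulated category with a $t$-structure, and let $\mathcal L\subset\mathcal D$ be a strictly full triangulated subcategory closed under direct summands. Suppose that, for every $G\in\mathcal L$, the morphism $t_{\le0}G\to G$ factors through an object of $\mathcal L\cap\mathcal D^{\le0}$. Then $\mathcal L$ is stable under truncation.
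\end{lemma}

\begin{proof}
Let $t_{\le0}G\to G'\to G$ be such a factorisation. For $X\in\mathcal D^{\le0}$ we have $\Hom(X,t_{\le0}G)\iso\Hom(X,G)$. Taking $X=G'$, we lift $G'\to G$ to $t_{\le0}G$. Taking $X=t_{\le0}G$, we see that the composite $t_{\le0}G\to G'\to t_{\le0}G$ is the identity. So $t_{\le0}G$ is a direct summand of $G'$ and lies in $\mathcal L$. The other truncations are obtained by shifts and cones.
\end{proof}

\end{document}
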